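\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\eps}{{\varepsilon}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\begin{document}

\title[Wave maps into spheres at the threshold]{Sharp growth of the scattering size at the threshold for energy-critical wave maps from $\R^{1+2}$ into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the spacetime norm of a wave map $\R^{1+2}\to\Sph^n$, $n\ge3$, can become as its energy increases to the threshold $4\pi$. No symmetry is assumed. Among solutions of energy at most $4\pi-\delta$, the supremum of the $q$-th power of the $L^q_t\dot W^{3/q,q}_x$ norm is asymptotic to an explicit multiple of $\log(1/\delta)$. The proof combines a Morawetz inequality and an induction on energy with a virial argument, which shows that a solution can come close to the harmonic spheres only once.
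\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for wave maps from $\R\times\R^2$ into the unit sphere $\Sph^n\subset\R^{n+1}$, $n\ge2$:
\begin{equation}\label{wm}
\begin{cases}
\phi_{tt}-\Delta\phi=(|\nabla\phi|^2-|\phi_t|^2)\phi\\
(\phi,\phi_t)(0)=(\phi_0,\phi_1).
\end{cases}
\end{equation}
Solutions conserve the energy
$$E(\phi)=\frac12\int_{\R^2}|\phi_t|^2+|\nabla\phi|^2\,dx .$$
The rescaling $\phi\mapsto\phi(t/\lambda,x/\lambda)$ preserves both the equation and the energy, so the problem is energy-critical. We work with \emph{classical} data: $(\phi_0,\phi_1)$ is smooth, takes values in $T\Sph^n$, and equals $(\text{const},0)$ outside a compact set.

Global regularity for small energy was proved by Tao \cite{tao:small}, and for general targets by Tataru \cite{tataru}. At large energy one meets the static solutions, that is, harmonic maps. A nonconstant harmonic map $\R^2\to\Sph^n$ of finite energy extends to a conformal harmonic map on $\Sph^2$ \cite{su}. Its energy is at least $4\pi$, with equality exactly when it parametrizes a great two-sphere \cite{calabi}. The minimizers thus form the family
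$$\cQ:=\Bigl\{O\,Q_0\Bigl(\frac{\cdot-y}{\lambda}\Bigr):O\in O(n+1),\ y\in\R^2,\ \lambda>0\Bigr\},\qquad
Q_0(x):=\frac{(2x,|x|^2-1,0)}{1+|x|^2},$$
where the last entry is the zero vector of $\R^{n-2}$. We call $y$ the center and $\lambda$ the scale.

Sterbenz and Tataru \cite{st1}, \cite{st2} proved the threshold theorem: every solution with $E(\phi)<4\pi$ is global and has finite spacetime norms. They remark in \cite[Section 1.2]{st2} that one would like a constructive bound for these norms in terms of the energy, and that this does not seem to follow from their results. Bounds by an unspecified function of the energy are known for hyperbolic targets (\cite{ks}, \cite{tao:large} and its sequels) and for radial maps into spheres \cite{ckl}; in neither setting is there a threshold. The closest result to ours is due to Duyckaerts and Merle \cite{dm}. Building on \cite{km}, they found the exact logarithmic rate at which the scattering size diverges at the threshold for the focusing energy-critical semilinear wave equation. We know of no corresponding result for \eqref{wm} without symmetry.

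Fix $q>6$. We measure solutions in the scale-invariant Strichartz space $L^q_t\dot W^{3/q,q}_x$. For a time interval $I$, set
$$S_I(\phi):=\int_I[\phi(t)]_q^q\,dt,\qquad [f]_q^q:=\int_{\R^2}\int_{\R^2}\frac{|f(x)-f(x')|^q}{|x-x'|^5}\,dx\,dx'.$$
For $E<4\pi$, let $M(E)$ be the supremum of $S_\R(\phi)$ over all solutions with classical data and $E(\phi)\le E$. Finally, let $-\nu^2$, with $\nu>0$, be the unique negative eigenvalue of
$$-\Delta-V\quad\text{on }L^2(\R^2),\qquad V:=|\nabla Q_0|^2=\frac{8}{(1+|x|^2)^2}.$$

\begin{theorem}\label{main}
Let $q>6$. Then $M(E)<\infty$ for every $E<4\pi$. If $n\ge3$, then
\begin{equation}\label{asymp}
\lim_{\delta\to0^+}\frac{M(4\pi-\delta)}{\log(1/\delta)}=\frac{[Q_0]_q^q}{\nu}.
\end{equation}
If $n=2$, then $M(E)$ stays bounded as $E\uparrow4\pi$.
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{main}}
The argument is organized around a distance $d(t)$ from the solution at time $t$ to the family $\cQ$. When $E(\phi)\le4\pi-\delta$, this distance is at least $\sqrt{2\delta}$.

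Section 2 collects the results we take from \cite{st1} and \cite{st2}, and deduces a short-time bound from them.

Section 3 treats the times at which $d$ is small. For $n\ge3$ a great two-sphere can slide off toward a pole, and this instability has rate $\nu$. Below the threshold the unstable mode controls all the others. Hence a visit to a neighborhood of $\cQ$ lasts at most about $\nu^{-1}\log(1/\delta)$, in units of the scale of the nearby harmonic sphere. Each unit of time contributes about $[Q_0]_q^q$ to the scattering size.

Sections 4 and 5 show that an interval on which $d$ is bounded below contributes only a constant. The key fact is that a solution whose energy lies almost entirely in one disc must soon disperse. This comes from the Morawetz inequality of \cite{grillakis}, \cite{tao:large}, \cite{st2}, and we follow the compactness analysis of \cite{st2}. We then run an induction on energy in the sense of Bourgain \cite{bourgain}. As in Tao's work on the quintic wave equation \cite{tao:nlw}, we start from a smallest disc of concentration and use finite speed of propagation, so that no stability theory is needed. Our disc is the smallest one that carries nearly all of the energy.

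Section 6 proves that there is at most one close visit to $\cQ$. Statements of this kind are the one-pass theorems of Nakanishi and Schlag \cite{ns}; see \cite{kns} for the critical semilinear equation. The virial identity for \eqref{wm} sees only the kinetic energy, so it gives no useful lower bound at a fixed time. We pair it with a maximal inequality in time instead.

The theorem is assembled in Section 7. Section 8 says what the argument does not give.

\subsection{Notation}
From now on, a \emph{wave map} is a global solution of \eqref{wm} with classical data and energy less than $4\pi$. By \cite[Corollary 1.4]{st2}, all classical data of energy less than $4\pi$ generate one, and it is smooth.

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ with $C$ depending only on $n$ and $q$; further dependence is shown by subscripts. The disc with center $y$ and radius $r$ is $B(y,r)$. We let $P_k$ be the Littlewood--Paley projection to spatial frequencies $|\xi|\sim2^k$. Recall that
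\begin{equation}\label{besov}
[f]_q^q\sim\sum_{k}2^{3k}\|P_kf\|_{L^q}^q,\qquad \sup_k\|P_kf\|_{L^\infty}\lesssim\|\nabla f\|_{L^2}.
\end{equation}

For a solution of \eqref{wm}, define
$$e=\tfrac12(|\phi_t|^2+|\nabla\phi|^2),\qquad p_j=\phi_t\cdot\partial_j\phi,\qquad
\Theta_{jk}=\partial_j\phi\cdot\partial_k\phi+\tfrac12\delta_{jk}(|\phi_t|^2-|\nabla\phi|^2).$$
Then
\begin{equation}\label{cons}
\partial_te=\operatorname{div}p,\qquad \partial_tp=\operatorname{div}\Theta,\qquad \operatorname{tr}\Theta=|\phi_t|^2,\qquad |p|\le e.
\end{equation}
The energy of a set at time $t$ is the integral of $e(t)$ over it. By \emph{finite speed} we mean both the local energy inequality that follows from \eqref{cons} and uniqueness in domains of dependence.

\section{Strichartz bounds and compactness}

We use four known facts. The first two are spacetime bounds.

\begin{proposition}\label{known1}
There are $\eps_0,\eps_*\in(0,1)$, depending only on $n$, such that the following hold for every wave map.

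(i) If $E(\phi)\le\eps_0$, then $S_\R(\phi)\lesssim E(\phi)$.

(ii) If $\sup_k\|P_k\phi\|_{L^\infty(I\times\R^2)}\le\eps_*$, then $S_I(\phi)\lesssim1$.
\end{proposition}

Part (i) is the small energy theorem \cite{tao:small}, \cite{tataru} in the form \cite[Theorem 1.1]{st1}. Part (ii) is the energy dispersed theorem \cite[Theorem 1.3]{st1}. Both are stated there for a norm that contains the Strichartz norms, and so dominates $(\sum_k2^{6k/q}\|P_k\phi\|_{L^q_{t,x}}^2)^{1/2}$. By \eqref{besov}, that norm controls $S_I(\phi)^{1/q}$.

The other two facts concern limits. We decrease $\eps_0$ if necessary.

\begin{proposition}\label{known2}
(i) Let $\phi_j$ be wave maps for which a fixed disc $B(x_0,r)$ has energy at most $\eps_0$ at time $t_0$. Let $X$ be a smooth timelike vector field, and suppose that $X\phi_j\to0$ in $L^2$ near $(t_0,x_0)$. Then a subsequence converges strongly in $H^1$, in a neighborhood of $(t_0,x_0)$, to a weak solution $\psi$ of the equation in \eqref{wm} with $X\psi=0$.

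(ii) A smooth solution in the cone $\{|x|<t\}$ that depends only on $x/t$, and has finite energy on the time slices, is constant.
\end{proposition}

Part (i) is \cite[Proposition 5.1]{st2}. Part (ii) is deduced in \cite{st2} (see Lemma 3.1 there, and Step 7 of Section 2) from theorems of Lemaire \cite{lemaire} and Qing \cite{qing}.

The next lemma is how an induction hypothesis will be used.

\begin{lemma}[Short-time bound]\label{short}
Let $0<E'<E''<4\pi$ and suppose that $M(E'')<\infty$. There are $c,C>0$ with the following property. If $\phi$ is a wave map and every disc of radius $r$ has energy at most $E'$ at time $t_0$, then $S_{[t_0-cr,\,t_0+cr]}(\phi)\le C$.
\end{lemma}

\begin{proof}
Normalize $r=1$ and $t_0=0$. Constants in this proof may depend on $E'$, $E''$ and $M(E'')$. Let $\kappa$ be small. For $y\in\R^2$, let $m_y\le E'$ be the energy of $B(y,1)$. Averaging with respect to $d\rho/\rho$, we find $\rho\in[\kappa,1/2]$ for which the loop $\gamma(\omega):=\phi(0,y+\rho\omega)$ obeys
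$$\int_{\Sph^1}|\gamma'|^2\le\frac{4m_y}{\log(1/\kappa)}.$$
In particular, $\gamma$ lies in a small cap.

Keep the data inside $B(y,\rho)$. On $\rho\le|x-y|\le2\rho$, interpolate linearly between $\gamma$ and one of its values, and project back to the sphere. Extend by that value further out, and take the velocity to vanish outside $B(y,\rho)$. Smoothing across the two circles costs arbitrarily little energy. We obtain classical data that agree with those of $\phi$ on $B(y,\kappa/2)$ and have energy at most $(1+O(1/\log(1/\kappa)))m_y$. Fix $\kappa$ so that this is at most $\min(E'',2m_y)$.

The resulting wave map $\phi^y$ satisfies $S_\R(\phi^y)\lesssim m_y$. This follows from Proposition \ref{known1}(i) if $m_y\le\eps_0/2$, and from $M(E'')<\infty$ otherwise. By finite speed, $\phi^y=\phi$ for $|t|\le\kappa/8$ and $|x-y|\le\kappa/4$. Sum over $y$ in a grid of mesh $\kappa/100$. As $\sum_ym_y\lesssim1$, this bounds the contribution of the pairs with $|x-x'|\le\kappa/8$ to $S_{[-\kappa/8,\kappa/8]}(\phi)$. For the remaining pairs we use
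$$\|\phi(t,\cdot+h)-\phi(t)\|_{L^q}^q\le2^{q-2}|h|^2\|\nabla\phi(t)\|_{L^2}^2$$
and the integrability of $|h|^{-3}$ at infinity.
\end{proof}

\section{Dynamics near the harmonic spheres}

The goal here is Proposition \ref{visit}, which computes the duration and the scattering size of one visit to a neighborhood of $\cQ$.

\subsection{The distance to $\cQ$}
For a wave map $\phi$ and $Q\in\cQ$, define
$$m_Q(t):=\Bigl(\int|\nabla Q|^2|\phi(t)-Q|^2\,dx\Bigr)^{1/2},\qquad d(t):=\inf_{Q\in\cQ}m_Q(t).$$
The function $d$ is continuous, since $|m_Q(t)-m_Q(t')|\le\sqrt{8\pi}\,\|\phi(t)-\phi(t')\|_{L^\infty}$.

Write $h=\phi-Q$. Using $-\Delta Q=|\nabla Q|^2Q$ and $2Q\cdot h=-|h|^2$, we get the exact identity
\begin{equation}\label{exact}
\|\nabla h\|_{L^2}^2+\|\phi_t\|_{L^2}^2+2(4\pi-E(\phi))=m_Q^2.
\end{equation}
Thus $m_Q$ controls the distance in the energy norm, and
\begin{equation}\label{floor}
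d(t)\ge\sqrt{2(4\pi-E(\phi))}>0.
\end{equation}
If $Q$ has scale $\lambda$, then $|\nabla Q|\le3/\lambda$. So \eqref{exact} gives $|m_Q'|\le3\lambda^{-1}m_Q$, that is,
\begin{equation}\label{gronwall}
m_Q(t)\le e^{3|t-t'|/\lambda}m_Q(t').
\end{equation}

We call $Q$ a \emph{best fit} at time $t$ if $m_Q(t)\le2d(t)$. Suppose that $Q,Q'\in\cQ$ have scales $\lambda,\lambda'$ and that $m_Q(t),m_{Q'}(t)\le m$, with $m$ small. Then
\begin{equation}\label{fits}
\lambda'=(1+O(m))\lambda,\qquad |\nabla Q'|=(1+O(m))|\nabla Q|\quad\text{pointwise}.
\end{equation}
Indeed, \eqref{exact} shows that $|\nabla Q|$ and $|\nabla Q'|$ are within $2m$ in $L^2$. The map $(y,\lambda)\mapsto\sqrt8\lambda/(\lambda^2+|x-y|^2)$ is an injective immersion into $L^2$, and two such profiles become orthogonal when their relative parameters diverge. Hence the scales and the centers differ by $O(m\lambda)$.

\subsection{The unstable mode}
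Let $\cH$ be the space with norm $(\int|\nabla g|^2+V|g|^2)^{1/2}$, and put
$$H(g):=\int|\nabla g|^2-V|g|^2\,dx.$$
Stereographic projection identifies $\cH$ with $H^1(\Sph^2)$ and $H(g)$ with $\int_{\Sph^2}|\nabla g|^2-2|g|^2$. In particular, $\cH$ embeds compactly in $L^2(V\,dx)$.

On scalar functions, $H$ has index one, and its kernel is spanned by the components of $Q_0$. A nontrivial attractive potential in the plane always has a bound state. Therefore $-\Delta-V$ has exactly one negative eigenvalue $-\nu^2$. Its eigenfunction $Y$ is smooth and decays exponentially. The functions with $\int Yg=0$ form the $H$-orthogonal complement of $Y$. On this subspace $H\ge0$, with equality only on the kernel.

Split vector-valued functions as $g=(g^\top,g^\perp)\in\R^3\times\R^{n-2}$, and define
$$a(g):=\int Yg^\perp\,dx\in\R^{n-2}.$$
If $g\cdot Q_0=0$, then $g^\top$ is a vector field on $\Sph^2$, and $H(g^\top)$ is the second variation of the energy at the identity map. It is nonnegative and vanishes exactly on the conformal Killing fields \cite{smith}.

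Let $\cT$ consist of those $g$ for which $g^\top$ is a conformal Killing field and each component of $g^\perp$ is in the scalar kernel. Every element of $\cT$ is the velocity of a curve in $\cQ$ through $Q_0$, generated by M\"obius maps and rotations. Since $H$ is a compact perturbation of the squared norm of $\cH$, it is coercive modulo $\cT$ on $\{g\cdot Q_0=0,\ a(g)=0\}$. Splitting off the multiples of $Y$ from $g^\perp$, we conclude that
\begin{equation}\label{coercive}
g\cdot Q_0=0,\quad H(g)\le0\quad\Longrightarrow\quad\min_{k\in\cT}\|g-k\|_{L^2(V\,dx)}\lesssim|a(g)|.
\end{equation}

\begin{lemma}\label{mode}
For a wave map $\phi$, write $m=m_{Q_0}(t)$, $d=d(t)$ and $a=a(\phi(t))$. Then
\begin{equation}\label{ode}
|a|+|a'|\lesssim m,\qquad a''=\nu^2a+O(m^2).
\end{equation}
Moreover, as $m\to0$, uniformly over all wave maps,
\begin{equation}\label{compare}
|a|\lesssim d+m^2,\qquad d\lesssim|a|+o(m).
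\end{equation}
\end{lemma}

\begin{proof}
Let $h=\phi-Q_0$, so that $\phi^\perp=h^\perp$. The first bound in \eqref{ode} follows from Cauchy--Schwarz and \eqref{exact}. By \eqref{wm},
$$a''-\nu^2a=\int Y\bigl(2\nabla Q_0\cdot\nabla h+|\nabla h|^2-|\phi_t|^2\bigr)\phi^\perp\,dx.$$
Use $|\phi^\perp|\le|h|$ in the first term and $|\phi^\perp|\le1$ in the other two. By \eqref{exact}, the right-hand side is $O(m^2)$.

This computation uses only \eqref{wm} and \eqref{exact}, so it also applies to a static solution $Q'\in\cQ$. It yields $|a(Q')|\lesssim\|Q'-Q_0\|_{L^2(V\,dx)}^2$. Take $Q'$ to be a best fit at time $t$. By \eqref{fits}, we have $\|\phi-Q'\|_{L^2(V\,dx)}\lesssim d\le m$. Hence
$$|a|\le|a(\phi-Q')|+|a(Q')|\lesssim d+m^2.$$

For the last claim, consider any sequence of wave maps and times with $m_j\to0$, and put $g_j=h_j/m_j$. By \eqref{exact}, the $g_j$ are bounded in $\cH$ and $H(g_j)\le0$. Along a subsequence, $g_j\to g$ weakly in $\cH$ and strongly in $L^2(V\,dx)$. Then $H(g)\le0$ and $a_j/m_j\to a(g)$. Also $g\cdot Q_0=0$, because $2g_j\cdot Q_0=-m_j|g_j|^2$.

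Let $k$ attain the minimum in \eqref{coercive}, and let $Q_s$ be a curve in $\cQ$ through $Q_0$ with velocity $k$. Testing the definition of $d_j$ with $Q_s$ at $s=m_j$ gives
$$\limsup d_j/m_j\le\|g-k\|_{L^2(V\,dx)}\lesssim\lim|a_j|/m_j.$$
The constant does not depend on the sequence, so \eqref{compare} follows.
\end{proof}

When $n=2$ we have $a=0$. Move a best fit to $Q_0$ by a symmetry. Then \eqref{compare} reads $d=o(d)$, which is impossible for small $d>0$. Thus
\begin{equation}\label{n2}
d(t)\gtrsim1\quad\text{for all wave maps and all $t$, if }n=2.
\end{equation}
For the rest of this section, $n\ge3$.

\begin{lemma}[One step]\label{step}
There are constants $C_0,s_0,L_0\ge1$, with $L_0\ge2s_0$, such that the following holds. Let $L\ge L_0$, let $d(0)$ be sufficiently small depending on $L$, and let $Q_0$ be a best fit at time $0$.

(a) For $|t|\le2L$ we have $d(t)\le C_0e^{\nu|t|}d(0)$, and each best fit at time $t$ has scale $1+O_L(d(0))$.

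(b) If $d(s_0)\ge d(0)$, then $d(L)\ge C_0^{-1}e^{\nu L}d(0)$, and $d(L+s)\ge d(L)$ whenever $s_0/2\le s\le2s_0$.
\end{lemma}

\begin{proof}
Write $d_0=d(0)$. By \eqref{gronwall}, $m_{Q_0}(t)\le2e^{6L}d_0$ for $|t|\le2L$. The claim about scales then follows from \eqref{fits}.

Put $a_\pm=\frac12(a(0)\pm a'(0)/\nu)$ and $b(t)=|a_+e^{\nu t}+a_-e^{-\nu t}|$. By \eqref{ode}, $|a(t)|=b(t)+O_L(d_0^2)$. So Lemma \ref{mode} provides $C_1\ge1$, independent of $L$, with $|a_\pm|\le C_1d_0$ and
\begin{equation}\label{db}
C_1^{-1}b(t)-o_L(d_0)\le d(t)\le C_1b(t)+o_L(d_0)\qquad(|t|\le2L).
\end{equation}
This proves (a).

Choose $s_0\ge1$ with $e^{\nu s_0/2}\ge4C_1^2$. If $d(s_0)\ge d_0$, then $b(s_0)\ge d_0/(2C_1)$, while $|a_-|e^{-\nu s_0}\le d_0/(4C_1)$. Hence $|a_+|\ge e^{-\nu s_0}d_0/(4C_1)$. If $L_0$ is large enough, \eqref{db} now gives
$$(2C_1)^{-1}|a_+|e^{\nu t}\le d(t)\le2C_1|a_+|e^{\nu t}\qquad(L\le t\le2L).$$
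Both claims in (b) follow.
\end{proof}

\subsection{The size of a visit}

\begin{proposition}[One visit]\label{visit}
For each sufficiently small $\theta>0$ there is $\eps_\theta\in(0,1)$ with the following property. Let $J$ be a compact interval on which $d\le\eps_\theta$. Let $\eps=\min_Jd$, and let $\lambda$ be the scale of a best fit at some time in $J$. Then all best fits at times in $J$ have scale $(1+O(\theta))\lambda$, and
\begin{align}
|J|/\lambda&\le\frac{2+O(\theta)}{\nu}\log\frac1\eps+O_\theta(1),\label{length}\\
S_J(\phi)&=\bigl([Q_0]_q^q+O(\theta)\bigr)|J|/\lambda+O(1).\label{size}
\end{align}
If $d=\eps_\theta$ at both endpoints of $J$, then \eqref{length} holds with equality.
\end{proposition}

\begin{proof}
Choose $L\ge L_0$ with $\theta\nu L\ge\log(2C_0)$. We take $\eps_\theta$ small depending on $L$ and $\theta$.

Let $t_0$ be a minimum point of $d$ on $J$. Given $t_j\in J$, let $\lambda_j$ be the scale of a best fit at $t_j$, and set $t_{j+1}=t_j+L\lambda_j$. We apply Lemma \ref{step} at each $t_j$, after a symmetry.

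If $t_1\in J$, the hypothesis of part (b) holds at $t_0$ by minimality. Since $\frac12\le\lambda_{j+1}/\lambda_j\le2$, the second conclusion of (b) passes this hypothesis from $t_j$ to $t_{j+1}$. Hence, as long as $t_{j+1}\in J$,
\begin{equation}\label{geom}
2\le e^{(1-\theta)\nu L}\le d(t_{j+1})/d(t_j)\le e^{(1+\theta)\nu L}.
\end{equation}
So there is a last index $N$ with $t_N\in J$, and $(1-\theta)\nu LN\le\log(1/\eps)$.

Also, \eqref{geom} gives $\sum_{j\le N}d(t_j)\le2\eps_\theta$. By part (a), all best fits on $[t_0,t_{N+1}]$ therefore have scale $(1+O_L(\eps_\theta))\lambda_0=(1+O(\theta))\lambda_0$. The part of $J$ to the right of $t_0$ thus has length $\lambda_0((1+O(\theta))LN+O(L))$.

If $d=\eps_\theta$ at the right endpoint, then (a) and \eqref{geom} also give $\eps_\theta\le e^{(1+\theta)\nu L(N+1)}\eps$, which is the matching lower bound for $N$. The same argument applies to the left of $t_0$. This proves everything except \eqref{size}.

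To prove \eqref{size}, suppose that $d(0)\le\eps_\theta$ and that $Q_0$ is a best fit at time $0$. Let $h=\phi-Q_0$. For $|t|\le2$, \eqref{exact} and \eqref{gronwall} give $\|\nabla h\|_{L^2}+\|\phi_t\|_{L^2}\lesssim\eps_\theta$. At these times, all discs of a small fixed radius therefore have energy at most $\eps_0/2$.

Fix $q_1\in(6,q)$. Apply Lemma \ref{short} with exponent $q_1$, $E'=\eps_0/2$ and $E''=\eps_0$. Since $[Q_0]_{q_1}<\infty$, we get $\int_{-2}^2[h]_{q_1}^{q_1}\,dt\lesssim1$. By \eqref{besov},
$$\int_{-2}^2[h]_q^q\,dt\lesssim\int_{-2}^2[h]_{q_1}^{q_1}\,\|\nabla h\|_{L^2}^{q-q_1}\,dt\lesssim\eps_\theta^{\,q-q_1}.$$
So $S_I(\phi)=[Q_0]_q^q|I|+O(\theta)$ for all intervals $I\subset[-2,2]$. Now cut $J$ into intervals of length $\lambda$ and one shorter interval, and apply this to each of them after a symmetry.
\end{proof}

\section{Concentration and the Morawetz inequality}

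This section is devoted to the following statement.

\begin{proposition}[Concentration is followed by dispersion]\label{disperse}
For every $\eta>0$ there are $c_1\in(0,\eps_0)$ and $K\ge1$ with the following property. Let $\phi$ be a wave map whose energy outside $B(0,1)$ at time $0$ is at most $c_1$. If $T\ge K$ and $d\ge\eta$ on $[0,T]$, then
$$\sup_k\|P_k\phi(T)\|_{L^\infty}\le\eps_*.$$
\end{proposition}

\subsection{Nearly static concentration}
A harmonic sphere uses up all of the available energy. So finding one locally already forces $d$ to be small.

\begin{lemma}\label{bubble}
Let $\phi_j$ be wave maps and let $R_j\to\infty$. Suppose that at time $0$ the disc $B(0,1)$ has energy $\eps_0$, and that every disc $B(x,1/2)$ with $|x|\le R_j$ has energy at most $\eps_0$. Let $I$ be $[0,1/10]$ or $[-1/10,0]$, and let $v\in\R^2$ satisfy $|v|<1$. If $(\partial_t+v\cdot\nabla)\phi_j\to0$ in $L^2(I\times B(0,R))$ for every $R$, then $d_j(0)\to0$.
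\end{lemma}

\begin{proof}
It suffices to argue along a subsequence. By finite speed and Proposition \ref{known2}(i), we may assume that $\phi_j\to\psi$ in $H^1_{loc}$ on the interior of $I\times\R^2$. The limit is not constant, since $B(0,2)$ has energy at least $\eps_0$ at all times in $I$. Its energy is at most $4\pi$.

Rotate so that $v=(|v|,0)$, and put $\gamma=(1-|v|^2)^{-1/2}$. Then
$$\psi(t,x)=Q(\gamma(x_1-|v|t),x_2),$$
where $Q$ is weakly harmonic on $\R^2$ with finite energy. By \cite{helein} and \cite{su}, $Q$ is smooth and conformal. Conformality gives $E(\psi)=\gamma E(Q)\ge4\pi\gamma$. Hence $v=0$ and $Q\in\cQ$.

After passing to a further subsequence, $\phi_j(t)\to Q$ almost everywhere for some $t\in I$. By dominated convergence, $m_Q(t)\to0$ along the sequence. By \eqref{gronwall}, so does $m_Q(0)$.
\end{proof}

\begin{corollary}\label{kinetic}
For every $\eta>0$ there is $\kappa>0$ with the following property. Let $\phi$ be a wave map with $E(\phi)>\eps_0$ and $d(t_0)\ge\eta$. Let $r$ be the least radius of a disc with energy $\eps_0$ at time $t_0$. Then the average of $\|\phi_t\|_{L^2}^2$ over each of the intervals $[t_0-r/10,t_0]$ and $[t_0,t_0+r/10]$ is at least $\kappa$.
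\end{corollary}

\begin{proof}
Otherwise, translate and rescale a sequence of counterexamples so that $t_0=0$ and the disc is $B(0,1)$. This contradicts Lemma \ref{bubble} with $v=0$.
\end{proof}

\subsection{The Morawetz inequality}
For $\sigma>0$ and $|x|\le t$, let $\tau=t+\sigma$ and $\rho=(\tau^2-|x|^2)^{1/2}$. A computation from \eqref{cons} gives
\begin{equation}\label{mordiv}
\partial_t\Bigl(\frac{\tau e+x\cdot p}{\rho}\Bigr)-\operatorname{div}\Bigl(\frac{\tau p+\Theta x}{\rho}\Bigr)=-\frac{|\tau\phi_t+x\cdot\nabla\phi|^2}{\rho^3}.
\end{equation}
Define
$$W_\sigma(t):=\int_{|x|\le t}\frac{\tau e+x\cdot p}{\rho}\,dx,\qquad F(t):=\int_{|x|\le t}\Bigl(e+\frac xt\cdot p\Bigr)dx.$$
The integrand of $F$ lies between $0$ and $2e$. If $\sigma\le t$, then $\sqrt{\sigma t}\le\rho\le2t$, and so
\begin{equation}\label{WF}
\tfrac12F(t)\le W_\sigma(t)\le\sqrt{t/\sigma}\,F(t)+4\pi\sqrt{\sigma/t}.
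\end{equation}

Let $p_r$ and $\Theta_{rr}$ denote radial components. The energy of $B(0,t)$ at time $t$ has derivative $\int_{|x|=t}(e+p_r)\ge0$. When we integrate \eqref{mordiv} over the cone, the density on the lateral boundary is
$$\frac{\tau(e+p_r)+t(p_r+\Theta_{rr})}{\rho}\le\sqrt{\frac{\tau+t}{\sigma}}\,(e+p_r),$$
because $\Theta_{rr}\le e$. Suppose now that $0<t_1\le1$, that $\sigma\le1$, and that the energy outside $B(0,t_1)$ at time $t_1$ is at most $c$. We obtain
\begin{equation}\label{mor}
W_\sigma(1)+\int_{t_1}^1\int_{|x|\le t}\frac{|\tau\phi_t+x\cdot\nabla\phi|^2}{\rho^3}\,dx\,dt\le W_\sigma(t_1)+c\sqrt{3/\sigma}.
\end{equation}

\subsection{Proof of Proposition \ref{disperse}}
Suppose that the proposition fails for some $\eta$. Take counterexamples with $c_1\to0$ and $T\to\infty$, shift time by $1$, and rescale by $T+1$. This gives wave maps $\phi_j$ and numbers $\ell_j,c_j\to0$ such that:
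\begin{itemize}
\item the energy outside $B(0,t)$ at time $t$ is at most $c_j$ for $\ell_j\le t\le1$;
\item $d_j\ge\eta$ on $[\ell_j,1]$;
\item $\sup_k\|P_k\phi_j(1)\|_{L^\infty}>\eps_*$.
\end{itemize}
Put $\sigma_j=\max(\ell_j,c_j)$ and $Z=t\partial_t+x\cdot\nabla$. We pass to subsequences freely.

\smallskip
\emph{Step 1: a nearly self-similar range of times.}
Apply \eqref{mor} and \eqref{WF} with $\sigma=t_1=\sigma_j$. Replacing $\tau$ by $t$ in the integrand costs $O(\int_{\sigma_j}^1\sigma_j^2t^{-3}dt)=O(1)$. Therefore
$$\int_{\sigma_j}^1\int_{|x|\le t}|Z\phi_j|^2\,\frac{dx\,dt}{t^3}\lesssim1.$$
By the pigeonhole principle, there is $T_j\in[\sqrt{\sigma_j},1/4]$ such that $\psi_j(t,x):=\phi_j(T_jt,T_jx)$ satisfies
$$\kappa_j:=\int_\Omega|Z\psi_j|^2\,dx\,dt\to0,\qquad\Omega:=\{1<t<4,\ |x|<t\}.$$

\smallskip
\emph{Step 2: no concentration in $\Omega$.}
We claim that for each $(t_0,x_0)\in\Omega$ there is a fixed disc about $x_0$ on which $\psi_j$ has energy at most $\eps_0$ at time $t_0$, for all large $j$.

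If not, there are $b_j\to0$ such that $B(x_0,b_j)$ has energy greater than $\eps_0$. Enlarging $b_j$, we may also assume that $\kappa_j/b_j\to0$. By the Hardy--Littlewood maximal inequality, there is $t_j$ with $|t_j-t_0|\le b_j$ and
\begin{equation}\label{goodtime}
\sup_{r>0}\frac1r\int_{\Omega\cap\{|t-t_j|\le r\}}|Z\psi_j|^2\,dx\,dt\lesssim\frac{\kappa_j}{b_j}.
\end{equation}

Let $r(x)$ be the largest radius for which $B(x,r(x))$ has energy $\eps_0$ at time $t_j$. This function is positive and Lipschitz, and $r(x_0)\le2b_j$ by finite speed. Let $x_j$ maximize $(\sqrt{b_j}-|x-x_0|)/r(x)$. Call the maximum $2R_j$, and put $r_j=r(x_j)$. Comparison with $x_0$ shows that $R_j\to\infty$ and $r_j\le2b_j$. Maximality also gives $r(x)\ge r_j/2$ for $|x-x_j|\le R_jr_j$.

Put $v=x_0/t_0$. Within distance $O(\sqrt{b_j})$ of $(t_0,x_0)$ we have
$$(\partial_t+v\cdot\nabla)\psi_j=t^{-1}Z\psi_j+O(\sqrt{b_j}\,|\nabla\psi_j|).$$
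Together with \eqref{goodtime}, this shows that the maps $\psi_j(t_j+r_jt,x_j+r_jx)$ satisfy the hypotheses of Lemma \ref{bubble}. Hence $d_j(T_jt_j)\to0$. This contradicts $d_j\ge\eta$ and proves the claim.

\smallskip
\emph{Step 3: $F_j(1)\to0$.}
By Step 2 and Proposition \ref{known2}(i), the $\psi_j$ converge in $H^1_{loc}(\Omega)$ to a weak solution that depends only on $x/t$. Its energy on time slices is at most $4\pi$. It corresponds to a weakly harmonic map on the hyperbolic plane, so it is smooth \cite{helein}. By Proposition \ref{known2}(ii), it is constant. Thus the energy density of $\psi_j$ tends to zero in $L^1_{loc}(\Omega)$.

Near the boundary of the cone we use
$$e+\frac xt\cdot p\le(e+p_r)+\Bigl(1-\frac{|x|}t\Bigr)e.$$
The flux of $e+p_r$ through each cone $t-|x|=\text{const}$ is at most $4\pi$. So the region $0\le t-|x|\le\beta$, $2\le t\le3$, contributes $O(\beta)$ to the spacetime integral of the left-hand side. As $\beta$ is arbitrary, there are $s_j\in[2T_j,3T_j]$ with $F_j(s_j)\to0$, where $F_j$ refers to $\phi_j$.

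Now restart the Morawetz inequality at $t_1=s_j$. Take $\sigma=\mu_js_j$, where $\mu_j=\max(F_j(s_j),\sqrt{\sigma_j})$. Since $\sigma\ge\sigma_j$, \eqref{WF} and \eqref{mor} give
$$F_j(1)\le2W_\sigma(1)\lesssim\sqrt{\mu_j}+c_j/\sqrt{\sigma_j}\to0.$$

\smallskip
\emph{Step 4: dispersion.}
At time $1$,
$$2(e+x\cdot p)=|\phi_t+x\cdot\nabla\phi|^2+|\nabla\phi|^2-|x\cdot\nabla\phi|^2.$$
For $|x|\le1$, this dominates both $(1-|x|^2)|\nabla\phi|^2$ and the square of the angular component of $\nabla\phi$. The energy outside the unit disc tends to zero. Hence the angular component of $\nabla\phi_j(1)$ tends to zero in $L^2(\R^2)$. Moreover, for each $\beta>0$, the full gradient tends to zero in $L^2$ outside $A_\beta:=\{1-\beta\le|x|\le1\}$.

Pick $k_j$ and $y_j$ with $|P_{k_j}\phi_j(1,y_j)|>\eps_*$. By Bernstein's inequality,
$$\|P_k\phi_j(1)\|_{L^\infty}\lesssim2^k\|\nabla\phi_j(1)\|_{L^1(A_\beta)}+\|\nabla\phi_j(1)\|_{L^2(\R^2\setminus A_\beta)}\lesssim2^k\sqrt\beta+o(1).$$
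So $k_j\to+\infty$.

The maps $f_j(x)=\phi_j(1,y_j+2^{-k_j}x)$ converge weakly to some $f$ with $\nabla f\in L^2$ and $|P_0f(0)|\ge\eps_*$. If $y_j$ stays away from the unit circle, then $\nabla f=0$. Otherwise $y_j\to\omega$ with $|\omega|=1$. Then the derivative of $f$ in the direction orthogonal to $\omega$ vanishes, and $\nabla f\in L^2$ again forces $\nabla f=0$. In either case $P_0f=0$, a contradiction. \qed

\section{Induction on energy}

\begin{proposition}[Bounds away from $\cQ$]\label{away}
We have $M(E)<\infty$ for all $E<4\pi$. Moreover, if $\phi$ is any wave map and $d\ge\eta>0$ on an interval $I$, then $S_I(\phi)\lesssim_\eta1$.
\end{proposition}

\begin{proof}
Fix $\eta$, and let $c_1$ and $K$ be given by Proposition \ref{disperse}. We first prove the following claim.

\smallskip
\emph{Let $\eps_0\le E\le4\pi$, and suppose that $M(E-c_1/2)<\infty$. Then $S_I(\phi)$ is bounded uniformly over all wave maps and intervals with $E(\phi)\le E$ and $d\ge\eta$ on $I$.}
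\smallskip

We may assume that $I$ is compact and that $E(\phi)>E-c_1$. Call a disc \emph{heavy} if its energy exceeds $E-c_1$ at some time in $I$. Heavy discs exist, and their radii are bounded below because $\phi$ is classical. After a translation and a rescaling, we may assume that $B(0,1)$ is heavy at time $0\in I$ and that no disc of radius $1/2$ is heavy.

The energy outside $B(0,1)$ at time $0$ is then at most $c_1$. Apply Proposition \ref{disperse} in both time directions. It gives $\sup_k\|P_k\phi(t)\|_{L^\infty}\le\eps_*$ for all $t\in I$ with $|t|\ge K$. By Proposition \ref{known1}(ii), these times contribute $O(1)$ to $S_I(\phi)$.

At every time in $I$, all discs of radius $1/2$ have energy at most $E-c_1$. So Lemma \ref{short} applies with $E'=E-c_1$ and $E''=E-c_1/2$. A bounded number of applications covers $I\cap[-K,K]$, and the claim follows.

Now let $E_1<4\pi$, and take $\eta=\sqrt{2(4\pi-E_1)}$. By \eqref{floor}, the condition $d\ge\eta$ holds automatically when $E(\phi)\le E_1$. The claim then says that $M(E-c_1/2)<\infty$ implies $M(E)<\infty$, for $\eps_0\le E\le E_1$. Starting from Proposition \ref{known1}(i), we reach $E_1$ in finitely many steps. This proves the first assertion. The second is the claim with $E=4\pi$.
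\end{proof}

\section{Preventing a second visit}

In this section $n\ge3$. We fix a small $\theta$ and write $\eps_1=\eps_\theta$ for the constant of Proposition \ref{visit}. Implicit constants may depend on $\theta$.

\begin{proposition}[No return]\label{onepass}
There is $\eps_2\in(0,\eps_1)$ with the following property. If $\phi$ is a wave map, $t_1<t_2$, and $d(t_1),d(t_2)\le\eps_2$, then $d<\eps_1$ on $[t_1,t_2]$.
\end{proposition}

\begin{proof}
Let $\eps_2$ be small, put $\Lambda=\log(1/\eps_2)$, and suppose that the conclusion fails. Pass to a component of $\{d>\eps_2\}$ on which $d$ reaches $\eps_1$, then translate and rescale. We may thus assume that
$$d(0)=d(1)=\eps_2,\qquad d\ge\eps_2\ \text{on }[0,1],\qquad\max_{[0,1]}d\ge\eps_1.$$
We will bound the measure of
$$G:=\{t\in[0,1]:d(t)\ge\eps_1/2\}$$
from above and from below.

\smallskip
\emph{The upper bound.}
Let $Q$ be a best fit at time $0$, with scale $\lambda$. We may assume that its center is the origin. By \eqref{gronwall}, $\eps_1\le2\eps_2e^{3/\lambda}$, and so $\lambda\lesssim1/\Lambda$. The energy of $Q$ outside $B(0,1)$ is $O(\lambda^2)$. By \eqref{exact} and finite speed, the energy of $\phi$ outside $B(0,2)$ is therefore $O(\Lambda^{-2})$ for all $t\in[0,1]$.

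Let $\chi$ be a smooth cutoff that equals $1$ on $B(0,2)$ and is supported in $B(0,3)$. Then \eqref{cons} gives the virial identity
$$\frac d{dt}\int\chi\,x\cdot p\,dx=-\|\phi_t\|_{L^2}^2+O(\Lambda^{-2}).$$
At $t=0$ and at $t=1$, \eqref{exact} gives $\|\phi_t\|_{L^2}\le2\eps_2$. So the boundary terms are $O(\eps_2)$, and
\begin{equation}\label{virial}
\int_0^1\|\phi_t\|_{L^2}^2\,dt\lesssim\Lambda^{-2}.
\end{equation}

By \eqref{floor}, $E(\phi)$ is close to $4\pi$. So $B(0,2)$ has energy greater than $\eps_0$ throughout $[0,1]$. At each $t\in G$, Corollary \ref{kinetic} therefore applies with $\eta=\eps_1/2$ and a radius $r\le2$. At least one of its two intervals lies in $[0,1]$. Hence the maximal function of $\mathbf 1_{[0,1]}\|\phi_t\|_{L^2}^2$ is $\gtrsim1$ on $G$. The maximal inequality and \eqref{virial} yield
\begin{equation}\label{Gsmall}
|G|\lesssim\Lambda^{-2}.
\end{equation}

\smallskip
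\emph{The lower bound.}
Let $J$ be the closure of a component of $\{t\in[0,1]:d(t)<\eps_1\}$. At least one endpoint $t'$ of $J$ satisfies $d(t')=\eps_1$. Let $\lambda'$ be the scale of a best fit at $t'$. Since $d\ge\eps_2$ on $J$, Proposition \ref{visit} gives $|J|\lesssim\Lambda\lambda'$. It also shows that all best fits on $J$ have scale at least $\lambda'/2$.

For $t\in J$, apply \eqref{gronwall} to a minimizing sequence for $d(t)$. We get
$$\eps_1=d(t')\le e^{6|t-t'|/\lambda'}d(t).$$
Thus $G$ contains every point of $J$ within $\lambda'/10$ of $t'$. Consequently $|G\cap J|\gtrsim|J|/\Lambda$. The set $G$ also contains all points of $[0,1]$ outside these components. Summing, we find that $|G|\gtrsim\Lambda^{-1}$.

This contradicts \eqref{Gsmall} once $\eps_2$ is small enough.
\end{proof}

\section{Proof of the main theorem}

The finiteness of $M(E)$ is part of Proposition \ref{away}. For $n=2$, the same proposition and \eqref{n2} bound $S_\R(\phi)$ uniformly over all wave maps. It remains to prove \eqref{asymp}. So let $n\ge3$, and fix a small $\theta$.

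\smallskip
\emph{The upper bound.}
Let $E(\phi)\le4\pi-\delta$, and let $I$ be a compact interval. Take $\eps_2$ from Proposition \ref{onepass}. Let $J$ be the smallest interval containing $\{t\in I:d(t)\le\eps_2\}$; it may be empty.

The set $I\setminus J$ consists of at most two intervals, on which $d>\eps_2$. By Proposition \ref{away}, they contribute $O_\theta(1)$. On $J$ we have $\sqrt{2\delta}\le d<\eps_\theta$, by \eqref{floor} and Proposition \ref{onepass}. Proposition \ref{visit} then gives
$$S_I(\phi)\le\Bigl(\frac{[Q_0]_q^q}{\nu}+O(\theta)\Bigr)\log\frac1\delta+O_\theta(1).$$
The right-hand side is independent of $I$ and $\phi$, so it bounds $M(4\pi-\delta)$.

\smallskip
\emph{The lower bound.}
Let $b=\sqrt{\delta/2\pi}$, and let $\mathbf e$ be a unit vector in $\{0\}\times\R^{n-2}$. The map
$$\sqrt{1-b^2}\,Q_0+b\,\mathbf e$$
takes values in $\Sph^n$ and has energy $4\pi-2\delta$. Modify it on $|x|\ge R$ so that it is constant for $|x|\ge2R$; this costs energy $O(R^{-2})$. Take $R$ large, and take zero initial velocity. We obtain a wave map with $E(\phi)\le4\pi-\delta$ and $d(0)\lesssim\sqrt\delta$.

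For small $\delta$, let $J$ be the component of $\{d\le\eps_\theta\}$ that contains $0$. By \eqref{floor} and \eqref{length}, its compact subintervals containing $0$ have bounded length. So $J$ is compact, and $d=\eps_\theta$ at both endpoints. The case of equality in Proposition \ref{visit} gives
$$M(4\pi-\delta)\ge S_J(\phi)\ge\Bigl(\frac{[Q_0]_q^q}{\nu}-O(\theta)\Bigr)\log\frac1\delta-O_\theta(1).$$

Let $\delta\to0$ and then $\theta\to0$. This proves \eqref{asymp}. \qed

\section{Remarks}

The limit in \eqref{asymp} is the same for all $n\ge3$. The proof also describes the solutions whose scattering size is large. Apart from a bounded amount, all of it is produced during a single visit to $\cQ$, in which the scale hardly changes.

Theorem \ref{main} does not answer the question of \cite{st2} in full. It determines the growth of a Strichartz norm, whereas the norm $S$ used there is stronger. Also, the constants in Sections 3 and 4 come from compactness. Thus the leading term in \eqref{asymp} is explicit, but we obtain no rate of convergence and no numerical bound for $M(E)$ at a given energy.

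For $n=2$, classical data of energy below $4\pi$ have degree zero. Lawrie and Oh \cite{lo} showed that degree-zero solutions continue to scatter for energies below $8\pi$. The behavior of the scattering size near $8\pi$ should be governed by pairs of bubbles, and we do not address it here.

\end{document}
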